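# Constructible sheaves are holonomic in mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that constructible étale sheaves on regular schemes of mixed characteristic have a singular support in the Frobenius–Witt cotangent bundle. This answers a question of T. Saito. For a regular scheme $X$ of finite type over a discrete valuation ring with perfect residue field, we prove that the singular support has dimension at most $\dim X$. These are the arithmetic counterparts of Beilinson's existence theorem and dimension bound over a field.

## 1. Introduction

Orgogozo [Or] proved that nearby cycles over an arbitrary base become constructible and compatible with base change after a modification of the base. His theory works in every characteristic, but it does not say where local acyclicity fails. Over a field, this is answered by Beilinson's theorem [Be]: a constructible sheaf on a smooth variety $X$ has a singular support in $T^*X$, of dimension $\dim X$. Together, these two results underlie Saito's theory of characteristic cycles [S1].

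In mixed characteristic the second result has been missing. Saito [S2, S3] constructed the *Frobenius–Witt cotangent bundle* $FT^*X$ on the characteristic $p$ fibre of a regular scheme $X$. He defined what it means for a sheaf $\mathcal F$ to be *micro-supported* on a closed conical subset of $FT^*X$. The *singular support* $SS\mathcal F$ is the smallest such subset, if there is one.

The best previous results known to me are the following.

- Saito [S3] computed $SS\mathcal F$ in some special cases and left its existence open.
- Saito [S4] proved the existence of a saturated relative variant. He deduced the existence of $SS\mathcal F$ itself only by admitting an unproved property of tensor products, and only for $X$ sufficiently ramified over the base.
- Hu and Yang [HY] constructed a relative singular support, either after shrinking the base or under a local acyclicity hypothesis.

Fix a prime $p$ and a finite field $\Lambda$ of characteristic $\ell\ne p$. A *sheaf* is an object of $D^b_c(-,\Lambda)$. All schemes are over $\mathbf Z_{(p)}$, and $X_0$ denotes the reduced subscheme of $X$ where $p$ vanishes.

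**Theorem A (existence).** *Let $X$ be a regular noetherian scheme such that $X_0$ is of finite type over a field with a finite $p$-basis. If a sheaf $\mathcal F$ on $X$ is micro-supported on $C$ and on $C'$, then it is micro-supported on $C\cap C'$. Every sheaf on $X$ has a singular support.*

**Theorem B (holonomicity).** *Let $\mathcal O$ be a discrete valuation ring of characteristic $(0,p)$ with perfect residue field. Let $X$ be a regular scheme of finite type over $\mathcal O$. For every sheaf $\mathcal F$ on $X$,*
$$\dim SS\mathcal F\le \dim X .$$

There is no smoothness, semistability, rank or tameness hypothesis. Theorem B applies in particular to regular schemes of finite type over $\mathbf Z$, localized at any $p\neq\ell$.

If $X$ is flat over $\mathcal O$ of dimension $n$, then $FT^*X$ has dimension $2n-1$. The bound $n$ is attained by a skyscraper sheaf at a closed point of $X_0$, whose singular support is a whole fibre. Equality can fail, because the constant sheaf has as singular support the zero section over $X_0$, of dimension $n-1$. We do not prove a lower bound for the dimensions of the components, and we do not construct a characteristic cycle.

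The singular support controls nearby cycles over general bases. Let $f:X\to Y$ be a smooth morphism of regular schemes of finite type over $\mathcal O$. By [S3, Prop. 1.2.4], $f$ is universally locally acyclic relative to $\mathcal F$ at every point of $X_0$ where no nonzero covector coming from $Y$ lies in $SS\mathcal F$. In §8 we deduce from Theorem B a Bertini theorem for sheaves.

**Method.** Theorem A follows from a reduction to divisors, by the affine bundle of Jouanolou's device [Jo]. For Theorem B we use the Radon transform and a Veronese embedding, following Beilinson. Over a field, the Radon transform is generically locally constant. Here it can be wildly ramified along the entire special fibre, and the main work (§§5–6) is to bound its singular support there.

For this we restrict to families of Witt vector arcs, an idea related to Borger's generic residual perfection [Bo]. Ramification theory shows that the discriminant of a covering is constant on the arcs with general first jet. A simultaneous normalization statement, analogous to Teissier's for families of curves, then takes the place of the Deligne–Laumon theorem [La].

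## 2. Definitions and standard facts

All functors are derived. In §§2–3, regular schemes satisfy the hypothesis of Theorem A, and morphisms between them are separated and of finite type. References to Saito's papers use the arXiv numbering.

### The cotangent bundle

Saito [S2] defines a module $F\Omega^1_X$ with a universal Frobenius–Witt derivation $w:\mathcal O_X\to F\Omega^1_X$. The defining relations are
$$w(ab)=b^pw(a)+a^pw(b),\qquad w(a+b)=w(a)+w(b)-\tfrac{(a+b)^p-a^p-b^p}{p}\,w(p),$$
where the fraction denotes the corresponding integral polynomial. For regular $X$ this module defines a vector bundle $FT^*X$ on $X_0$. Write $F$ for Frobenius. We use three properties [S2, Props. 2.6, 2.3, 2.10].

- **(D1)** For $x\in X_0$, the map $w$ induces an injection $F^*(\mathfrak m_x/\mathfrak m_x^2)\to F\Omega^1_X\otimes k(x)$. It is bijective if $k(x)$ is perfect.
- **(D2)** If $W=V(f_1,\dots,f_c)\subset M$, then $F\Omega^1_W$ is the quotient of $F\Omega^1_M|_W$ by the $w(f_i)$.
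- **(D3)** If $q:M\to X$ is smooth, there is a locally split exact sequence $0\to q^*F\Omega^1_X\to F\Omega^1_M\to F^*\Omega^1_{M/X}\to0$ on $M_0$.

For a morphism $h:W\to X$ of regular schemes and $z\in W_0$, put
$$K_z(h)=\ker\big(F\Omega^1_X\otimes k(z)\to F\Omega^1_W\otimes k(z)\big).$$
Let $C\subset FT^*X$ be closed and conical. We say that $h$ is *$C$-transversal at $z$* if $K_z(h)$, viewed as a scheme, meets the inverse image of $C$ at most in $0$. This is an open condition on $z$, since it fails on the image of a closed subset of a projective bundle. We say that $h$ is *$C$-transversal* if the condition holds at every $z\in W_0$.

### Micro-supports

A morphism $h$ is *$\mathcal F$-transversal* if the canonical map
$$h^*\mathcal F\otimes h^!\Lambda\to h^!\mathcal F$$
is an isomorphism. The following formal properties are in [S3, §1.1] and [S4, Lemmas 1.1.5, 1.1.7, 1.1.8, 1.1.12].

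- **(T1)** A morphism $h$ is $\mathcal F$-transversal if $h$ is smooth or $\mathcal F$ is locally constant. Transversality satisfies two-out-of-three in distinguished triangles. If $q$ is smooth, then $qh$ is $\mathcal F$-transversal if and only if $h$ is $q^*\mathcal F$-transversal.
- **(T2)** A closed immersion with open complement $j$ is $\mathcal F$-transversal if and only if $\mathcal F\otimes j_*\Lambda\to j_*j^*\mathcal F$ is an isomorphism.
- **(T3)** Let $f:X\to Y$ be proper, and let $h'$ be the base change of $h:W\to Y$ by $f$. Suppose that all four schemes are regular and that $h$ and $h'$ have the same virtual relative dimension. If $h'$ is $\mathcal F$-transversal, then $h$ is $f_*\mathcal F$-transversal. The converse holds if $f$ is finite.

**Definition** [S3, Def. 3.1.1]. A sheaf $\mathcal F$ is *micro-supported on $C$* if:

1. $C$ contains the zero covector at every point of $X_0$ in the closed support of $\mathcal F$;
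2. every $C$-transversal morphism $h:W\to X$ of regular schemes is $\mathcal F$-transversal on a neighbourhood of $W_0$.

Condition 1 will be evident whenever we need it.

## 3. Existence

A *divisor test* on $X$ consists of a smooth morphism $M\to X$, a regular divisor $H\subset M$, and a point $z\in H_0$. We write $h:H\to X$ for the composite.

Let $g$ be a local equation of $H$. Then $w(g)\ne0$ at $z$ by (D1). By (D2) and (D3),
$$K_z(h)=\big(F\Omega^1_X\otimes k(z)\big)\cap k(z)\,w(g)\quad\text{inside } F\Omega^1_M\otimes k(z).\tag{1}$$
Thus $\dim K_z(h)\le1$. If $K_z(h)=0$, then $dg\neq0$ in $\Omega^1_{M/X}\otimes k(z)$, so $h$ is smooth at $z$.

**Proposition 1.** *Condition 2 holds if and only if every divisor test that is $C$-transversal at $z$ is $\mathcal F$-transversal near $z$. It suffices to consider closed points $z$ of $H_0$.*

*Proof.* Necessity follows from the openness of $C$-transversality. The last assertion follows from the same openness, because $H_0$ is Jacobson.

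For sufficiency, let $h:W\to X$ be $C$-transversal and let $y\in W_0$. Near $y$, factor $h$ as a closed immersion $W\subset M$ followed by a smooth morphism $q:M\to X$. We may assume that $W=V(f_1,\dots,f_c)$, where the $f_i$ are part of a regular system of parameters at every point of $W$. If $c=0$, then $h$ is smooth. Otherwise consider
$$\rho:\mathbf P^{c-1}_M\to M,\qquad H=\Big\{\sum a_if_i=0\Big\}\subset\mathbf P^{c-1}_M .$$
The divisor $H$ is regular. Indeed, it is smooth over $M\setminus W$, and at a point above $W$ its equation is a regular parameter.

We have $\mathbf P^{c-1}_W\subset H$, and $\mathbf P^{c-1}_W\to W$ is smooth. So for every $z\in\rho^{-1}(y)$,
$$K_z(H\to X)\subset K_z(\mathbf P^{c-1}_W\to X)=K_y(h)\otimes k(z).$$
Hence $H\to X$ is $C$-transversal at each such $z$. By hypothesis it is $\mathcal F$-transversal on a neighbourhood of $\rho^{-1}(y)$. Since $\rho$ is proper, we may shrink $M$ around $y$ and assume that $H\to X$ is $\mathcal F$-transversal everywhere.

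Put $\mathcal G=q^*\mathcal F$, and let $j'$ be the inclusion of $\mathbf P^{c-1}_M\setminus H$. By (T1) and (T2), the map
$$\rho^*\mathcal G\otimes j'_*\Lambda\to j'_*j'^*\rho^*\mathcal G$$
is an isomorphism. Apply $\rho_*$ and the projection formula. We find that the canonical map
$$\mathcal G\otimes(\rho j')_*\Lambda\to(\rho j')_*(\rho j')^*\mathcal G\tag{2}$$
is an isomorphism.

Now $\rho j'=jv$, where $j:M\setminus W\to M$ is the inclusion and $v$ is a Zariski locally trivial $\mathbf A^{c-1}$-bundle. The adjunction $\mathrm{id}\to v_*v^*$ is an isomorphism. It identifies (2) with $\mathcal G\otimes j_*\Lambda\to j_*j^*\mathcal G$. By (T2) and (T1), $h$ is $\mathcal F$-transversal near $y$. ∎

**Proof of Theorem A.** Consider a divisor test that is $(C\cap C')$-transversal at $z$. The space $K_z(h)$ is zero or a line. A closed conical subset of a line is either the whole line or contained in $\{0\}$. Therefore the test is $C$-transversal or $C'$-transversal at $z$. In either case it is $\mathcal F$-transversal near $z$. Proposition 1 gives the first assertion.

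A divisor test that is $FT^*X$-transversal at $z$ is smooth at $z$. So $\mathcal F$ is micro-supported on $FT^*X$. The micro-supports of $\mathcal F$ thus form a nonempty family of closed subsets of a noetherian space, stable under finite intersections. Such a family has a smallest member. ∎

## 4. Reductions and functoriality

### Change of base ring

To prove Theorem B, we may assume that $\mathcal O$ is complete with algebraically closed residue field.

To see this, let $\mathcal O'$ be the completed strict henselization of $\mathcal O$, and denote base change by a prime. The map $\mathcal O\to\mathcal O'$ is regular, and it is ind-étale modulo $p^2$. Since $F\Omega^1$ depends only on the reduction modulo $p^2$ [S2, Cor. 2.4], the bundle $FT^*X'$ is the pull-back of $FT^*X$ along the integral map $X'_0\to X_0$. The image $C$ of $SS\mathcal F'$ is therefore closed, of the same dimension.

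Take a divisor test that is $C$-transversal at $z$. Its base change is $\mathcal F'$-transversal near a point above $z$. The map in (T2) commutes with regular base change, by Popescu's theorem and smooth base change. By flatness, its cone vanishes at all generizations of $z$. The cone is constructible, so it vanishes near $z$. Hence $SS\mathcal F\subset C$.

### Conventions

From now on $\mathcal O$ is complete, with uniformizer $\pi$, fraction field $K$ and algebraically closed residue field $k$. Put $S=\operatorname{Spec}\mathcal O$. Singular supports are taken on regular schemes of finite type over $S$.

By (D1), we identify the closed points of $FT^*X$ with pairs $(x,\xi)$, where $x\in X_0$ is closed and
$$\xi\in T^*_xX:=\mathfrak m_x/\mathfrak m_x^2 .$$
We describe constructible sets by their closed points.

For $X$ smooth over $S$, let $\Pi\subset FT^*X$ be the line subbundle spanned by $w(\pi)$. The image of $\xi\in T_x^*X$ in $T^*_xX_k=T^*_xX/k\pi$ is written $\bar\xi$.

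For a smooth morphism $q$, let $q^\circ C$ be the set of pull-backs of covectors in $C$. For a proper morphism $f:X\to Y$, let $f_\circ C$ be the set of covectors on $Y$ whose pull-back at some point of $X$ lies in $C$. Both sets are closed and conical.

By (T1), the singular support of a locally constant sheaf lies in the zero section. In a distinguished triangle, the singular support of each term lies in the union of the other two.

**Lemma 2.**

(a) *If $q:M\to X$ is smooth, then $SS(q^*\mathcal F)\subset q^\circ SS\mathcal F$.*

(b) *If $q$ is étale, then the part of $SS\mathcal F$ over $q(M)$ lies in the closure of the image of $SS(q^*\mathcal F)$. In particular, $SS$ commutes with restriction to open subsets.*

(c) *If $f:X\to Y$ is smooth and proper, then $SS(f_*\mathcal F)\subset f_\circ SS\mathcal F$.*

(d) *If $i:X\to Y$ is a closed immersion, then $SS(i_*\mathcal F)\subset i_\circ SS\mathcal F$. Moreover, $SS(i_*\mathcal F)$ contains every covector whose restriction to $X$ is a nonzero element of $SS\mathcal F$.*

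*Proof.* (a) If $h$ is $q^\circ SS\mathcal F$-transversal, then $qh$ is $SS\mathcal F$-transversal by (D3). Apply (T1).

(b) Let $C$ be the union of that closure and all the fibres over $X\setminus q(M)$. Take a $C$-transversal divisor test. If $z$ lies over $X\setminus q(M)$, the test is smooth at $z$. Otherwise pull it back by $q$, and use that $\mathcal F$-transversality is étale local.

(c) Let $h:W\to Y$ be $f_\circ SS\mathcal F$-transversal, with base change $h'$. By (D3), $K_{z'}(h')$ is the pull-back of $K_z(h)$ whenever $z'$ lies over $z$. So $h'$ is $\mathcal F$-transversal near its special fibre. By properness, it is $\mathcal F$-transversal over a neighbourhood of $W_0$. Apply (T3).

(d) Take a divisor test $H=V(g)\subset M$ on $Y$ that is $i_\circ SS\mathcal F$-transversal at a closed point $z$. We may assume that $z$ lies over a point $x$ of the support of $\mathcal F$. Put $M_X=M\times_YX$.

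The kernel of $T_z^*M\to T_z^*M_X$ is the conormal space of $X$ at $x$, which is contained in $i_\circ SS\mathcal F$. By (1), the class of $g$ is not in this kernel. So $H_X=H\times_YX$ is a regular divisor of $M_X$ near $z$. If the class of $g|_{M_X}$ came from $SS\mathcal F$, the class of $g$ would come from $i_\circ SS\mathcal F$. Hence $H_X\to X$ is $SS\mathcal F$-transversal at $z$, and (T3) gives the first assertion.

For the second, let $C\subset FT^*X$ consist of the zero section and the covectors all of whose lifts to $Y$ lie in $SS(i_*\mathcal F)$. This set is closed, because $FT^*Y|_X\to FT^*X$ is open. We must show that $\mathcal F$ is micro-supported on $C$.

Take a divisor test $H=V(g)\subset M$ on $X$ that is $C$-transversal at a closed point $z$. We may assume $K_z(h)\neq0$. Then the class of $g$ is a covector $\xi\in T_x^*X$ outside $C$. Choose a lift $\xi'\in T^*_xY$ outside $SS(i_*\mathcal F)$.

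Near $z$, write $M=M'\times_YX$ with $M'$ smooth over $Y$. Lift $g$ to a function $g'$ on $M'$ whose class at $z$ is $\xi'$. Then $V(g')\to Y$ is $i_*\mathcal F$-transversal near $z$. By the converse in (T3), $H\to X$ is $\mathcal F$-transversal near $z$. ∎

## 5. Families of local fields with constant discriminant

For a perfect $k$-algebra $R$, put $\mathcal O_R=\mathrm W(R)\otimes_{\mathrm W(k)}\mathcal O$. This is the unique $\pi$-adically complete flat $\mathcal O$-algebra with reduction $R$.

Every element of $\mathcal O_R[1/\pi]$ has a unique Teichmüller expansion $\sum_j[r_j]\pi^j$. Since $R$ is reduced, membership in $\pi^a\mathcal O_R$ can be tested at the points of $\operatorname{Spec}R$. An element of valuation $a$ at every point is $\pi^a$ times a unit.

Let $B$ be a finite free $\mathcal O_R$-algebra of rank $d\ge2$, with basis $b_1,\dots,b_d$, whose discriminant is $\pi^\nu$ times a unit. For a perfect $R$-algebra $R'$, put $B_{R'}=B\otimes_{\mathcal O_R}\mathcal O_{R'}$.

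Let $\mathcal M(R')$ be the set of $T\in\pi^{-\nu}B_{R'}$ whose characteristic polynomial has all its non-leading coefficients in $\pi\mathcal O_{R'}$. Call such a $T$ *Eisenstein* if the constant coefficient is $\pi$ times a unit.

Let $R\to\kappa$ be a map to an algebraically closed field. We say that it has *type $\delta$* if $B_\kappa[1/\pi]$ is a field whose discriminant over $\mathcal O_\kappa[1/\pi]$ has valuation $\delta$. In that case:

- the extension is totally ramified;
- its ring of integers lies between $B_\kappa$ and $\pi^{-\nu}B_\kappa$;
- its maximal ideal is $\mathcal M(\kappa)$, and its uniformizers are the Eisenstein elements.

We use the following theorem of Bhatt and Scholze [BS, Thm. 4.1]. On perfect rings, $R\mapsto\mathrm W(R)$ is a sheaf for the v-topology, and finite projective $\mathrm W(R)$-modules form a stack. Here $R\to R'$ is a *v-cover* if every map from $R$ to a valuation ring lifts to $R'$ after an extension of the valuation ring.

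**Proposition 3.**

(a) *Having type $\delta$ is a constructible condition on $\operatorname{Spec}R$.*

(b) *Let $R$ be the perfection of a regular noetherian local $k$-algebra $R_0$ with residue field $k$. If all points of $\operatorname{Spec}R$ have the same type $\delta$, then $\mathcal M(R)$ contains an Eisenstein element.*

*Proof.* The elements
$$T=\sum_{i=1}^d\sum_{j=-\nu}^{0}[t_{ij}]\pi^jb_i\tag{3}$$
form a set of representatives for $\pi^{-\nu}B_{R'}/\pi B_{R'}$. They are parametrized by the perfection of $\mathbf A^{d(\nu+1)}_R$. The Teichmüller coordinates of the coefficients of the characteristic polynomial are functions on this space.

(a) A point has type $\delta$ if and only if it admits an Eisenstein element whose characteristic polynomial has discriminant of valuation $\delta$. Since $d\ge2$, adding an element of $\pi B_\kappa$ to a uniformizer gives a uniformizer. So the element may be taken of the form (3). The conditions on the $t_{ij}$ are the vanishing or nonvanishing of finitely many functions. Chevalley's constructibility theorem gives (a).

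(b) *Step 1: an Eisenstein element exists on a v-cover.* The condition $T\in\mathcal M$ on (3) is closed. Since perfection is a universal homeomorphism, it defines a reduced closed subscheme $I\subset\mathbf A^{d(\nu+1)}_{R_0}$.

At a geometric point we have $I(\kappa)=\mathcal M(\kappa)/\pi B_\kappa$. This module has length
$$s=d-1+(\nu-\delta)/2 .$$
Choose a basis $e_i$ of $\mathcal M(\kappa)$ such that the $\pi^{n_i}e_i$ form a basis of $\pi B_\kappa$. The expressions $\sum_i\sum_{0\le j<n_i}[r_{ij}]\pi^je_i$ define a morphism from the perfection of $\mathbf A^s_\kappa$ to $I_\kappa$ that is bijective on $\kappa$-points. So every geometric fibre of $I$ is irreducible of dimension $s$.

Let $I'$ be the closure of the generic fibre of $I$. It contains the zero section, so all its fibres are nonempty. They have dimension at least $s$, by the theorem on fibre dimensions. Hence $I'=I$.

Thus $I$ is irreducible and equidimensional over the normal scheme $\operatorname{Spec}R_0$. By Chevalley's criterion [EGA IV, 14.4.4], it is universally open over $\operatorname{Spec}R_0$.

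The Eisenstein locus in $I$ is an affine open subscheme that meets every fibre. It is universally open and surjective over $\operatorname{Spec}R_0$, so generizations lift after every base change. Its perfection is therefore a v-cover $\operatorname{Spec}R_1\to\operatorname{Spec}R$. By construction, $\mathcal M(R_1)$ contains an Eisenstein element $T$.

*Step 2: descent.* An element of $\pi^{-\nu}B_{R'}$ belongs to $\mathcal M(R')$ if and only if it belongs to $\mathcal M(\kappa)$ at every geometric point. So $\mathcal M(R')$ is an $\mathcal O_{R'}$-module, and $\mathcal M$ is a v-sheaf.

Let $R'$ be a perfect $R_1$-algebra. At each geometric point, $T,T^2,\dots,T^d$ is a basis of $\mathcal M(\kappa)$. In particular these elements lie in $\mathcal M(R')$. Their determinant with respect to the $b_i$ has constant valuation, so they form a basis of $B_{R'}[1/\pi]$. In this basis, the coordinates of an element of $\mathcal M(R')$ are integral at every point, hence integral. Thus $T,\dots,T^d$ is a basis of $\mathcal M(R')$.

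By the theorem of Bhatt and Scholze, $\mathcal M(R)$ is finite projective over $\mathrm W(R)$, and its formation commutes with base change. In particular $\mathcal M(R)\to\mathcal M(k)$ is surjective. Since $R$ is local, any lift of a uniformizer is Eisenstein. ∎

## 6. The singular support at the generic point of the special fibre

We need one result from ramification theory. Let $E\subset E_1$ be an extension of henselian discrete valuation fields. Let $\bar k_E\subset\bar k_{E_1}$ be algebraic closures of the residue fields. The extension is *tangentially dominant* if
$$\operatorname{Sym}_{\bar k_E}H_1(L_{\bar k_E/\mathcal O_E})\to\operatorname{Sym}_{\bar k_{E_1}}H_1(L_{\bar k_{E_1}/\mathcal O_{E_1}})$$
is injective, where $L$ denotes the cotangent complex.

**Theorem R** (Saito [S5, Thm. 2.3], [S6, Prop. 4.2.4]). *Let $E'/E$ be a finite Galois extension with group $G$ and Abbes–Saito filtration $(G^r)$. Let $E_1/E$ be tangentially dominant with perfect residue field. For every rational $r>1$, the inclusion $\operatorname{Gal}(E'E_1/E_1)\subset G$ identifies the classical upper ramification group of index $r-1$ with $G^r$.*

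We also use that $\bigcup_{r>1}G^r$ is the wild inertia subgroup [AS, Prop. 3.7].

**Theorem 4.** *Let $X$ be smooth over $S$ and let $\mathcal F$ be a sheaf on $X$. Over a dense open subset of $X_k$, every fibre of $SS\mathcal F$ is contained in a finite union of lines.*

*Proof.* Let $\eta$ be a generic point of $X_k$, and let $m$ be the relative dimension there. By Lemma 2(b) and the theorem on fibre dimensions, it suffices to prove that $\dim SS\mathcal F\le m+1$ after replacing $X$ by an étale neighbourhood of $\eta$.

### Step 1. Reduction to a totally wild local system

We may assume that:

- $X=\operatorname{Spec}A$ and $X_k$ are integral;
- there are étale coordinates $x_1,\dots,x_m\in A$;
- the cohomology sheaves of $\mathcal F$ are locally constant on $X_k$ and on $X_K$.

By Lemma 2(d), the direct image of a local system on $X_k$ has singular support in $\Pi$. So we may assume that $\mathcal F=j_!\mathcal L$, where $j:X_K\to X$ is the inclusion and $\mathcal L$ is a local system.

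Let $\mathcal O_E$ be the strict henselization of $X$ at $\eta$, with fraction field $E$. Over $E$, the sheaf $\mathcal L$ corresponds to a representation $V$ of a finite Galois group $G=\operatorname{Gal}(E'/E)$. The wild inertia subgroup $P$ is a normal $p$-subgroup, and $E'^P=E(\pi^{1/e})$ for some $e$ prime to $p$.

The representation $V^P$ is a direct summand of $V$. After an étale localization, the corresponding summand of $j_!\mathcal L$ is pulled back from $S$. Its singular support lies in $\Pi$ by Lemma 2(a). So we may assume that $V\neq0$ and $V^P=0$. In particular $d=|G|\ge2$.

After a further étale localization, $\mathcal O_{E'}$ spreads out to a finite free $A$-algebra $B$ such that:

- $\operatorname{Spec}B[1/\pi]\to X_K$ is a $G$-torsor;
- $\mathcal L$ is the local system associated with this torsor and $V$;
- the discriminant of $B$ is $\pi^\nu$ times a unit.

### Step 2. The discriminant is constant on arcs with general first jet

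For a perfect $k$-algebra $R$, an *$R$-arc* is an $\mathcal O$-algebra map $\gamma:A\to\mathcal O_R$. Write
$$\gamma(x_i)=\sum_{j\ge0}[u_{ij}]\pi^j .$$
Since the $x_i$ are étale coordinates, giving $\gamma$ amounts to giving its reduction $\bar\gamma\in X_k(R)$ and the elements $u_{ij}$ for $j\ge1$. So arcs are represented by the perfection $J_\infty$ of $X_k\times\mathbf A^\infty$.

The *first jet* of $\gamma$ is the point $(\bar\gamma,(u_{i1})_i)$ of $J_1=X_k\times\mathbf A^m$. The *type* of a geometric point of $J_\infty$ is the type, in the sense of §5, of the pull-back of $B$.

**Claim.** *There are an integer $\delta$ and a nonempty open subset $\Omega\subset J_1$ such that every point of $J_\infty$ above $\Omega$ has type $\delta$.*

Let $\gamma:A\to\mathcal O_\kappa$ be a geometric point of $J_\infty$ above the generic point of $J_1$. Extend it to a local map $\mathcal O_E\to\mathcal O_\kappa$. Let $k_E$ be the residue field of $E$, and let $\bar k_E$ be its algebraic closure in $\kappa$. The elements $u_{i1}$ are algebraically independent over $\bar k_E$.

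We check that $E_\gamma=\mathcal O_\kappa[1/\pi]$ is tangentially dominant over $E$. The $x_i$ give a $p$-basis of $k_E$, so
$$k_E^{1/p}=\mathcal O_E[y_1,\dots,y_m]/(\pi,\ x_1-y_1^p,\dots,x_m-y_m^p).$$
These relations form a regular sequence, and their relative differentials vanish in the quotient. Hence their classes form a basis of $H_1(L_{k_E^{1/p}/\mathcal O_E})$.

They also give a basis of $H_1(L_{\bar k_E/\mathcal O_E})$. Indeed, they remain independent because $H_2$ of the cotangent complex of a field extension vanishes. The target has dimension $m+1$, being an extension of $H_1(L_{\bar k_E/k_E})\cong\Omega^1_{k_E}\otimes\bar k_E$ by the line spanned by $\pi$.

To compute the map to $H_1(L_{\kappa/\mathcal O_\kappa})=\kappa\,\pi$, send $y_i$ to $[u_{i0}^{1/p}]$. The class of $x_i-y_i^p$ then maps to $u_{i1}\pi$. So the map of symmetric algebras is
$$\bar k_E[Z_0,\dots,Z_m]\to\kappa[Z_0],\qquad Z_0\mapsto Z_0,\quad Z_i\mapsto u_{i1}Z_0 .$$
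It is injective by algebraic independence.

By Theorem R, the subgroup $\operatorname{Gal}(E'E_\gamma/E_\gamma)\subset G$ contains $P$. It surjects onto $G/P$, because $\pi$ is a uniformizer of $E_\gamma$. So it equals $G$, and $B\otimes_AE_\gamma$ is a field.

By Theorem R again, the upper ramification filtration of this field extension does not depend on $\gamma$. The upper filtration determines the lower filtration, and hence the discriminant. So all these $\gamma$ have the same type $\delta$.

By Proposition 3(a), the set of points of $J_\infty$ not of type $\delta$ is constructible. It is therefore the inverse image of a constructible subset of $X_k\times\mathbf A^{ma}$ for some $a\ge 1$. Its image in $J_1$ is constructible and misses the generic point. This proves the claim.

After shrinking $X$, we may take $\Omega=\{\Phi\ne0\}$, where $\Phi\in(A/\pi)[u_1,\dots,u_m]$ has at least one invertible coefficient.

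### Step 3. The candidate micro-support

Let $x\in X_k$ be a closed point with coordinates $a_i\in k$. The space $T_x^*X$ has the basis $\pi,\ x_i-[a_i]$. Under (D1), this basis corresponds to $w(\pi),\ w(x_i)$.

A $k$-arc with first jet $(x,u)$ induces the linear form
$$v_u:T_x^*X\to\pi\mathcal O/\pi^2\mathcal O\cong k,\qquad v_u(\pi)=1,\quad v_u(x_i-[a_i])=u_i .$$
For $\xi\in T_x^*X\setminus k\pi$, the set $\{u:v_u(\xi)=0\}$ is an affine hyperplane in $k^m$. It determines the line $k\xi$. Call $\xi$ *exceptional* if $\Phi(x,\cdot)$ vanishes identically on this hyperplane.

The nonzero polynomial $\Phi(x,\cdot)$ has finitely many linear factors. So the exceptional covectors at $x$ lie on finitely many lines. The exceptional covectors form a constructible subset of $FT^*X$, which therefore has dimension at most $m+1$.

Let $C$ be the union of its closure with $\Pi$. Then $C$ is closed and conical, and $\dim C\le m+1$. We shall show that $j_!\mathcal L$ is micro-supported on $C$.

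### Step 4. A vanishing statement

**Claim.** *Let $h:W\to X$ be a morphism of regular schemes of finite type over $S$, and let $z\in W_0$ be closed. Suppose that $\dim K_z(h)\le1$ and that $h$ is $C$-transversal at $z$. Let $A_0$ be the strict henselization of $W$ at $z$. Then*
$$R\Gamma(\operatorname{Spec}A_0[1/\pi],\mathcal L)=0 .$$

Put $x=h(z)$. Since $\Pi\subset C$, we have $\pi\notin\mathfrak m_z^2$. So $W$ is smooth over $S$ at $z$.

The space $K_z(h)$ is zero or is spanned by a non-exceptional covector outside $k\pi$. Hence there is $u\in k^m$ with $\Phi(x,u)\ne0$ and $v_u(K_z(h))=0$. Then $v_u$ is induced by a linear form $v$ on $T_z^*W$. Choose $t_1,\dots,t_r\in\mathfrak m_z$ lifting a basis of $\ker v$. Together with $\pi$, they form a regular system of parameters.

Put $R_0=A_0/\pi$, let $R$ be its perfection, and let
$$A_n=A_0[t_1^{1/p^n},\dots,t_r^{1/p^n}] .$$
Each $A_n$ is a strictly henselian regular local ring, free of rank $p^{nr}$ over $A_0$. The $t_i$ form a $p$-basis of $R_0$, so $A_n/\pi=R_0^{1/p^n}$. Hence the $\pi$-adic completion of $\varinjlim A_n$ is $\mathcal O_R$. In it each $t_i$ is a Teichmüller element, because it has compatible $p$-power roots.

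We obtain an $R$-arc $A\to A_0\to\mathcal O_R$. At the closed point of $\operatorname{Spec}R$, the map $A_0\to\mathcal O$ kills the $t_i$. So it induces $v$ on $T^*_zW$, and the first jet at that point is $(x,u)\in\Omega$. Since $R$ is local and $\Omega$ is open, all of $\operatorname{Spec}R$ maps into $\Omega$.

By Step 2 and Proposition 3(b), there is an Eisenstein element
$$T=\pi^{-\nu}\sum c_ib_i,\qquad c_i\in\mathcal O_R,$$
where $(b_i)$ is a basis of $B$ over $A$.

For large $n$, choose $c_i'\in A_n$ congruent to $c_i$ modulo $\pi^{\nu d+2}$. Let $f$ be the characteristic polynomial of $T'=\pi^{-\nu}\sum c'_ib_i$. Its coefficients lie in $A_n[1/\pi]$, and they are congruent modulo $\pi^2\mathcal O_R$ to those of the characteristic polynomial of $T$. Since $A_n/\pi\to R$ is injective and local, $f$ is an Eisenstein polynomial over $A_n$.

Consider $B'=A_n[Y]/(f(Y))$. In this ring, $\pi$ is $Y^d$ times a unit. So $B'$ is a strictly henselian regular local ring, with parameters $Y$ and the $t_i^{1/p^n}$.

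The map
$$B'[1/\pi]\to B\otimes_AA_n[1/\pi],\qquad Y\mapsto T',$$
is an isomorphism. Indeed, both sides are free of rank $d$ over $A_n[1/\pi]$ and the source is a domain, so the map is generically an isomorphism. It is also finite, and the source is normal.

By Gabber's absolute purity theorem [ILO, Exp. XVI, Thm. 3.1.1], the cohomology of $\operatorname{Spec}B'[1/Y]$ with coefficients in $\Lambda$ is $\Lambda$ in degree $0$, is $\Lambda(-1)$ in degree $1$, and vanishes otherwise. Up to the twist, degree $1$ is generated by the Kummer class of $Y$.

The group $G$ preserves $B'$, which is the integral closure of $A_n$. It multiplies $Y$ by units, and the units of $B'$ are $\ell$-th powers. So $G$ acts trivially on these cohomology groups.

Since $P$ has order invertible in $\Lambda$, we have $H^*(G,V)=H^*(G/P,V^P)=0$. The Hochschild–Serre spectral sequence now gives
$$R\Gamma(\operatorname{Spec}A_n[1/\pi],\mathcal L)=0 .$$

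Finally, $A_0\to A_n$ is finite flat of degree invertible in $\Lambda$. The trace map [SGA 4, XVII 6.2.3] makes $R\Gamma(\operatorname{Spec}A_0[1/\pi],\mathcal L)$ a direct summand of this zero complex. This proves the claim.

### Step 5. Conclusion

Apply Step 4 to the identity of $X$. It shows that $j_*\mathcal L$ vanishes at all closed points of $X_k$. By constructibility, $j_!\mathcal L=j_*\mathcal L$.

Now take a divisor test $h:H\to X$ that is $C$-transversal at $z$. After shrinking $H$, it is $C$-transversal everywhere. Let $j_H:H_K\to H$ be the inclusion. Then
$$h^!j_!\mathcal L=h^!j_*\mathcal L=j_{H*}h_K^!\mathcal L .$$
By purity, $h_K^!\mathcal L$ is a shift and twist of $h_K^*\mathcal L$. So Step 4 and constructibility show that $h^!j_!\mathcal L$ vanishes on $H_0$.

The sheaf $h^*j_!\mathcal L$ also vanishes on $H_0$. Over $K$, transversality holds because $\mathcal L$ is locally constant. Thus $h$ is $j_!\mathcal L$-transversal. By Proposition 1, $SS(j_!\mathcal L)\subset C$. ∎

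## 7. Proof of Theorem B

Let $\mathbf P=\mathbf P^N_S$ with $N\ge2$, and let $\mathbf P^\vee$ be the dual projective space. For $(x,\xi)\in FT^*\mathbf P\setminus\Pi$, let $\lambda(x,\xi)\in\mathbf P^\vee_k$ be the hyperplane through $x$ with conormal $\bar\xi$.

The map $\lambda$ is a morphism of schemes, namely the composite
$$FT^*\mathbf P\setminus\Pi\to\mathbb P(F^*T^*\mathbf P_k)\to\mathbb P(T^*\mathbf P_k)\to\mathbf P^\vee_k .$$
The middle arrow is a base change of Frobenius. It is a finite universal homeomorphism, so it does not affect dimensions.

**Lemma 5.** *Let $\mathcal G$ be a sheaf on $\mathbf P$, and let $D\subset SS\mathcal G$ be closed and irreducible. If $\lambda:D\setminus\Pi\to\mathbf P_k^\vee$ is dominant, then $\dim D\le N+1$.*

*Proof.* Let $Q\subset\mathbf P\times_S\mathbf P^\vee$ be the universal hyperplane. Its projections $q$ and $q^\vee$ are smooth and proper. Let $\mathcal R=q^\vee_*q^*\mathcal G$ be the Radon transform.

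We recall the inversion formula. The map $a:Q\times_{\mathbf P^\vee}Q\to\mathbf P\times_S\mathbf P$ is a $\mathbf P^{N-2}$-bundle off the diagonal $\Delta$, and a $\mathbf P^{N-1}$-bundle over $\Delta$. The powers of the hyperplane class give a map
$$\bigoplus_{i=0}^{N-2}\Lambda(-i)[-2i]\to a_*\Lambda$$
with cone $\Lambda_\Delta(1-N)[2-2N]$. By proper base change and the projection formula, we get a distinguished triangle
$$\mathcal E\to q_*q^{\vee*}\mathcal R\to\mathcal G(1-N)[2-2N]\to ,$$
where $\mathcal E$ is pulled back from $S$. Lemma 2(a) and (c) give
$$SS\mathcal G\subset\Pi\cup q_\circ q^{\vee\circ}SS\mathcal R .$$

Let $(x,\xi)\in SS\mathcal G\setminus\Pi$. Then there is $(y,\zeta)\in SS\mathcal R$ with $(x,y)\in Q$ and
$$q^*\xi=q^{\vee*}\zeta\quad\text{in }T^*_{(x,y)}Q .$$
Restricting this equality to the fibre of $q^\vee$ over $y$ shows that $y=\lambda(x,\xi)$.

Since $q^*$ is injective and $\xi\notin k\pi$, we have $\zeta\notin k\pi$. By symmetry, $x$ corresponds to the hyperplane of $\mathbf P_k^\vee$ through $y$ with conormal $\bar\zeta$. So $(y,\zeta)$ determines $x$, and then it determines $\xi$, compatibly with scaling.

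By Theorem 4, for $y$ in a dense open subset of $\mathbf P_k^\vee$, the fibre of $SS\mathcal R$ at $y$ lies in finitely many lines. For such $y$, the set $\lambda^{-1}(y)\cap SS\mathcal G$ therefore lies in finitely many lines. The general fibre of $D\setminus\Pi\to\mathbf P_k^\vee$ thus has dimension at most $1$. ∎

### The case $X=\mathbf P^m_S$

Suppose that $SS\mathcal F$ has an irreducible component $C$ with $\dim C\ge m+2$. Then $m\ge1$ and $C\not\subset\Pi$.

Let $i:X\to\mathbf P=\mathbf P^N_S$ be the Veronese embedding of degree $3$, and put $D=i_\circ C$. The set $D$ is irreducible, and
$$\dim D=\dim C+N-m\ge N+2 .$$
By Lemma 2(d), a dense subset of $D$ lies in $SS(i_*\mathcal F)$, so all of $D$ does. We show that $\lambda$ is dominant on $D\setminus\Pi$. This will contradict Lemma 5.

The map $C\setminus\Pi\to\mathbb P(T^*X_k)$, $(x,\xi)\mapsto(x,[\bar\xi])$, has fibres of dimension at most $2$. So its image contains an irreducible locally closed subvariety $\Gamma$ of dimension $m$.

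Let $\mathcal V$ be the space of cubic forms over $k$, of dimension $N+1$. Put
$$Z=\big\{\big((x,[\bar\xi]),f\big)\in\Gamma\times\mathcal V:\ f(x)=0,\ df(x)\in k^\times\bar\xi\,\big\}.$$
This is a nonempty open subset of a vector bundle of rank $N+1-m$ over $\Gamma$. So $Z$ is irreducible of dimension $N+1$.

Consider $Z\times_{\mathcal V}Z$. The part where the two points of $X_k$ coincide is the diagonal, because $df(x)$ determines $[\bar\xi]$. Cubic forms take arbitrary first-order jets at two distinct points, in every characteristic. So the remaining part has dimension at most $2m+(N+1-2m)=N+1$.

Hence $\dim(Z\times_{\mathcal V}Z)=\dim Z$. It follows that $Z\to\mathcal V$ is generically finite onto its image. Since $\dim Z=\dim\mathcal V$, it is dominant.

Take $((x,[\bar\xi]),f)\in Z$, with $(x,\xi)\in C$. Choose $\xi'\in T_x^*\mathbf P$ such that $\bar\xi'$ is a nonzero conormal vector of the hyperplane defined by $f$. After scaling $\xi'$ and adding a multiple of $\pi$, its restriction to $X$ is $\xi$. Then $\xi'\in D\setminus\Pi$ and $\lambda(x,\xi')=[f]$. So $\lambda$ is dominant on $D\setminus\Pi$, which is the required contradiction.

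Therefore $\dim SS\mathcal F\le m+1$.

### The general case

By Lemma 2(b), the question is local on $X$. So assume that $X$ is connected, that $X_0\neq\emptyset$, and that there is a closed immersion $i:X\to\mathbf A^m_S$. Its codimension is $c=m+1-\dim X$.

Extend $i_*\mathcal F$ by zero to $\mathbf P^m_S$. The case just proved gives $\dim SS(i_*\mathcal F)\le m+1$.

Let $C$ be an irreducible component of $SS\mathcal F$. If $C$ lies in the zero section, then $\dim C\le\dim X$. Otherwise $i_\circ C\subset SS(i_*\mathcal F)$ by Lemma 2(d). Then $\dim C+c\le m+1$, that is, $\dim C\le\dim X$. This proves Theorem B. ∎

## 8. A Bertini theorem for sheaves

We keep the conventions of §4. Parametrize linear forms $\sum a_iX_i$ on $\mathbf P^N_S$, modulo $\pi^2$, by points $(\alpha,\beta)\in k^{2N+2}$, where $a_i\equiv[\alpha_i]+[\beta_i]\pi$.

**Corollary C.** *Let $X\subset\mathbf P^N_S$ be a regular locally closed subscheme, and let $\mathcal F$ be a sheaf on $X$. There is a dense Zariski open subset $U\subset k^{2N+2}$ with the following property. If the equation of a hyperplane $H$ lies in $U$ modulo $\pi^2$, then on a neighbourhood of $X_0$ the scheme $X\cap H$ is a regular divisor, and its inclusion $h$ satisfies*
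$$h^*\mathcal F(-1)[-2]\xrightarrow{\ \sim\ }h^!\mathcal F .$$

*Proof.* Let $C\subset FT^*\mathbf P^N_S|_X$ be the inverse image of the union of $SS\mathcal F$ and the zero section. By Theorem B, applied to each connected component of $X$, we have $\dim C\le N+1$. So the projectivization of $C$ has dimension at most $N$.

Fix a point $(x,[\xi])$ of this projectivization, and trivialize $\mathcal O(1)$ near $x$. The linear forms modulo $\pi^2$ form an $\mathcal O$-module of length $2N+2$. It surjects onto $\mathcal O_{\mathbf P^N_S,x}/\mathfrak m_x^2$, which has length $N+2$. The inverse image of the line $k\xi$ is a submodule of length $N+1$. As in the proof of Proposition 3, it is a subvariety of dimension $N+1$.

As $(x,[\xi])$ varies, these subvarieties sweep out a constructible set of dimension at most $2N+1$. Let $U$ be the complement of its closure and of the locus $\alpha=0$.

Let $H$ have its equation in $U$. At every closed point $x$ of $X_0\cap H$, the class of that equation in $T_x^*X$ is nonzero and lies outside $SS\mathcal F$. So near $X_0$, the scheme $X\cap H$ is a regular divisor and $h$ is $\mathcal F$-transversal. Finally, $h^!\Lambda=\Lambda(-1)[-2]$ by absolute purity. ∎

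**Remark.** A condition modulo $\pi$ would not suffice. Suppose that $K$ and $\Lambda$ contain the $p$-th roots of unity. Let $\mathcal L$ be a nontrivial rank one local system on $\mathbf G_{m,K}$ trivialized by $y^p=x$. By §6, we have $j_!\mathcal L=j_*\mathcal L$ near a general point $a\in k^\times$. But $\mathcal L$ is trivial on the section $x=[a]$. For this section $h$, the sheaf $h^!j_!\mathcal L$ is nonzero at the closed point, while $h^*j_!\mathcal L$ vanishes there. So every general residue class contains a section that is not transversal.
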